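# Signed Coulomb particles in the plane annihilate at the Langevin rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the many-particle limit of positive and negative point charges in the plane that interact by the unregularised Coulomb force and annihilate on contact. For all times, and for diffusivities $\nu_n\to\nu\ge0$ with $\nu_n\gg(\log n)^2/n$, the densities satisfy
$$\partial_t\rho_\pm\pm\operatorname{div}(\rho_\pm E)=\nu\Delta\rho_\pm-2\rho_+\rho_- .$$
This differs from the Chapman–Rubinstein–Schatzman–E equation, which is the limit in one dimension and was the expected limit in two. We also prove that this equation fails to describe annihilation at every smaller noise level, including for the deterministic dynamics with independent initial positions.

## 1. Problem and results

Let $g(x)=-\frac1{2\pi}\log|x|$ and $K=-\nabla g$, so that $\operatorname{div}K=\delta_0$. Consider $n$ particles $x_i\in\mathbb R^2$ with signs $b_i=\pm1$, driven by independent Brownian motions:
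$$dx_i=\frac{b_i}{n}\sum_{j\ne i}b_jK(x_i-x_j)\,dt+\sqrt{2\nu_n}\,dB_i .\tag{1.1}$$
Two particles of opposite sign are removed when they meet, and sums run over surviving particles. This is the standard model for screw dislocations and Ginzburg–Landau vortices of both signs.

Throughout, $T<\infty$ is arbitrary and $0\le\nu_n\to\nu<\infty$. The pairs $(x_i(0),b_i)$ are independent, with a bounded, compactly supported probability density $\rho^0=(\rho_+^0,\rho_-^0)$ on $\mathbb X=\mathbb R^2\times\{\pm\}$. Put
$$\mu_n^\pm(t)=\frac1n\sum_{b_i=\pm1}\delta_{x_i(t)},\qquad \kappa_n=\mu_n^+-\mu_n^-,\qquad R_n=\frac1n\sum_l\delta_{(t_l,y_l)},$$
where $(t_l,y_l)\in Q_T=[0,T]\times\mathbb R^2$ are the times and places of annihilation. We regard $\mu_n=(\mu_n^+,\mu_n^-)$ as a measure on $\mathbb X$.

### Previous results

On the line and without noise, van Meurs, Peletier and Požár [13] proved that $\kappa_n$ converges to the solution of
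$$\partial_t\kappa+\operatorname{div}(|\kappa|E)=\nu\Delta\kappa,\qquad E=K*\kappa,\tag{1.2}$$
with $\nu=0$. Van Meurs [12] extended this to many other potentials. Both proofs use the ordering of the line.

In the plane, (1.2) with $\nu=0$ is the Chapman–Rubinstein–Schatzman–E model [2, 5], studied in [1, 11]. The known planar Coulomb limits do not include annihilation:

- Duerinckx [4], Serfaty [18] and Nguyen–Serfaty [16] treat one species.
- Garroni, van Meurs, Peletier and Scardia [7] treat two signs with a slowly vanishing regularisation.
- Van Meurs, Peletier and Slangen [14] treat (1.1) without removal, along subsequences, for $\nu>1/(2\pi)$.

Van Meurs and Tardy [15] proved that (1.1) with removal is well posed for fixed $n$ and $\nu_n>0$. Both [14] and [15] leave the limit with annihilation open, and [15] names the equations of [1, 11] as the expected answer.

### New results

A *solution* of
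$$\partial_t\rho_\pm\pm\operatorname{div}(\rho_\pm E)=\nu\Delta\rho_\pm-R,\qquad E=K*\kappa,\quad\kappa=\rho_+-\rho_-,\tag{1.3}$$
consists of a weakly continuous curve $\rho(t)$ of subprobability measures on $\mathbb X$ starting at $\rho^0$, and a function $R\ge0$. We require that $\rho_\pm,\rho_\pm E,R\in L^1(Q_T)$ and that (1.3) holds in distributions. Limit points of $(\mu_n,R_n)$ are taken in law, with the weak topology on measures and the Skorokhod topology on curves.

**Theorem 1.** *Assume $n\nu_n/(\log n)^2\to\infty$. Then $(\mu_n,R_n)$ is tight, and every limit point is almost surely a solution of (1.3) with $\rho_\pm\le\|\rho^0\|_\infty$ and*
$$R=2\rho_+\rho_- .\tag{1.4}$$
*If $\nu>0$, or if $\rho^0$ is Lipschitz, then (1.3)–(1.4) has exactly one bounded solution $\rho$. In that case $\mu_n(t)\to\rho(t)$ in the bounded-Lipschitz distance, uniformly on $[0,T]$, in probability.*

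The coupling constant of [15] is $\gamma=1/(4\pi n\nu_n)$. Theorem 1 therefore covers $c/n\le\gamma\ll(\log n)^{-2}$, which is the whole weak-coupling range up to a logarithmic factor.

**Theorem 2.** *Let $\nu_n\ge0$ be any convergent sequence, for example $\nu_n\equiv0$. Almost surely (1.1) is globally defined, and each collision involves exactly two particles, of opposite sign. The sequence $(\mu_n,R_n)$ is tight. Every limit point is almost surely a solution of (1.3) with $R\log R\in L^1(Q_T)$.*

**Corollary 3.** *In the setting of Theorem 2, almost surely the following holds. If the limiting charge $\kappa$ is a bounded weak solution of (1.2) with $E\ne0$ almost everywhere, then $R=0$ and $\|\kappa(t)\|_{L^1}=1$ for almost every $t$.*

For example, put $u=\pi|x|^2$ and
$$\kappa(t,x)=\frac{1_{\{u<2\}}-1_{\{2<u<3-t/3\}}}{3+t},\qquad 0\le t<3 .$$
The enclosed charge $Q=\int_0^u\kappa$ is Lipschitz, is positive for $u>0$, and satisfies $\partial_tQ+|\partial_uQ|Q=0$. So $\kappa$ solves (1.2) with $\nu=0$, and it loses mass on the circle $u=2$. By Corollary 3, deterministic particles sampled from $\kappa(0)$ do not converge to it, along any subsequence or on any interval $[0,T]$.

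We do not identify $R$ when $\nu_n\lesssim(\log n)^2/n$. That remains open.

### Idea of the proof

The relative drift of an opposite pair is $-\frac2nK$, whose flux into the origin is $2/n$. If incoming particles were independent, this would give (1.4). This is Langevin's 1903 argument for the recombination of ions [9]. Reaction terms have been derived rigorously for short-range interactions at fixed diffusivity [8, 19].

We do not prove independence directly. Instead we compare two entropy balances. The microscopic balance contains the cost of keeping particles of *equal* sign apart, which we show is at least $\iint(\rho_+^2+\rho_-^2)$. The macroscopic balance contains $\iint(\rho_+-\rho_-)^2$ in its place. Their difference gives
$$\mathbb E\iint\Big(R\log\frac{R}{2\rho_+\rho_-}-R+2\rho_+\rho_-\Big)\le0,$$
which forces (1.4).

Combining lower bounds with a chain rule follows the scheme of Sandier and Serfaty [17]. Fisher information was used to control singular forces in [6]. Our lower bound is similar in spirit to the energy bound for the dilute Bose gas [10].

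## 2. A regularised system

Unless stated otherwise, constants depend only on $\rho^0$, $T$ and $\sup_n\nu_n$. Write $x_{ij}=x_i-x_j$ and $r_{ij}=|x_{ij}|$. Let $X$ be the vector of surviving positions, and let $B_r$ be the disc of radius $r$ about $0$.

Fix a smooth radial probability density $\varphi$ supported in $B_{1/2}$, and put $\chi=\varphi*\varphi$. Set $\varphi_r=r^{-2}\varphi(\cdot/r)$, $\chi_r=\varphi_r*\varphi_r$, $g_r=g*\chi_r$ and $K_r=K*\chi_r$. Then
$$K_r(x)=K(x)\int_{B_{|x|}}\chi_r,\qquad |K_r(x)-K_r(y)|\le C\frac{|x-y|}{|x||y|}.\tag{2.1}$$
The first formula is Newton's theorem. For the second, let $|x|\le|y|$. Use $|K_r|\le|K|$ if $|x-y|\ge|y|/2$, and $|\nabla K_r|\le C|\cdot|^{-2}$ otherwise.

In the *soft system* with parameter $\eta>0$, the drift is $v_i=\frac{b_i}n\sum_jb_jK_\eta(x_{ij})$. Each opposite pair is removed at rate $\frac2n\chi_\eta(x_{ij})$, and $y_l$ is the position of its positive particle. Let $A_=$ and $A_{\ne}$ be the sums of $\frac2n\chi_\eta(x_{ij})$ over unordered pairs of equal and of opposite sign. Then
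$$\operatorname{div}v=A_=-A_{\ne},\qquad |v\cdot X|=\Big|\frac1n\sum_{i<j}b_ib_jK_\eta(x_{ij})\cdot x_{ij}\Big|\le\frac n{4\pi}.\tag{2.2}$$
Thus the removal rate equals the rate at which attraction compresses phase space. The soft system is only a tool: Proposition 6 shows that it converges to (1.1) as $\eta\to0$ at fixed $n$.

Freeze removed particles at their last positions. By (2.2), Itô's formula and Doob's inequality,
$$\mathbb E\sup_{t\le T}\frac1n\sum_{i=1}^n|x_i(t)|^2\le C.\tag{2.3}$$

### Densities

Let $\Lambda$ be the measure on $\bigsqcup_{N\le n}\mathbb X^N$ equal to $n^N/N!$ times Lebesgue measure on $\mathbb X^N$. Let $Z_t$ list the surviving particles in uniformly random order, and let $F_t$ be its density with respect to $\Lambda$. Initially $F_0=\frac{n!}{n^n}(\rho^0)^{\otimes n}$.

Let $P_t$ be the solution operator of
$$\partial_tf=\nu_n\Delta f-\operatorname{div}(vf)-A_{\ne}f=\nu_n\Delta f-v\cdot\nabla f-A_=f,\tag{2.4}$$
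and put $\Gamma_{y,y'}f(Z)=f(Z,(y,+),(y',-))$. For symmetric $f$,
$$\int A_{\ne}f\,d\Lambda=2n\iint\chi_\eta(y-y')\int\Gamma_{y,y'}f\,d\Lambda\,dy\,dy'.\tag{2.5}$$

Let $W_t=(t_l,y_l,y_l')_{l\le k}$ record the pairs removed up to time $t$. On records with $t_1<\dots<t_k\le t$, use the measure $\Lambda'_t=\sum_k\prod_{l\le k}2n\chi_\eta(y_l-y_l')\,dt_l\,dy_l\,dy_l'$. Conditioning on successive removals shows that $(Z_t,W_t)$ has the following density with respect to $\Lambda\otimes\Lambda_t'$:
$$\widetilde F_t=P_{t-t_k}\Gamma_{y_k,y_k'}P_{t_k-t_{k-1}}\cdots\Gamma_{y_1,y_1'}P_{t_1}F_0 .$$

**Lemma 4.** *There is $a>0$ such that, uniformly in $n$, $\eta$ and $t\le T$,*
$$\widetilde F_t\le e^{Cn-a|X|^2-a\sum_l|y_l|^2},\qquad F_t\le e^{Cn-a|X|^2}.\tag{2.6}$$
*If $k\ge0$ is a function on $\mathbb R^2$ with $n\|k\|_{L^1}\le\varepsilon\le\frac12$, then*
$$\mathbb E\,\frac1n\sum_i\Big(1\wedge\sum_{j\ne i}k(x_{ij})\Big)\le\frac{C}{\log(1/\varepsilon)}.\tag{2.7}$$

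*Proof.* Let $a(t)=(1+4\nu_nt)^{-1}$. By (2.2), $\exp(nt-a(t)|X|^2)$ is a supersolution of (2.4). Also $F_0\le e^{Cn-|X|^2}$. The maximum principle gives the first bound, and integrating out the record gives the second.

For (2.7), by symmetry it suffices to bound $Y=\sum_i\big(1\wedge\sum_{j<i}k(x_{ij})\big)$. For independent Gaussian positions, the conditional mean of the $i$-th term given the earlier positions is at most $C\varepsilon$. Hence (2.6) gives $\mathbb Ee^{\lambda Y}\le\exp(Cn+Cn\varepsilon e^\lambda)$. Take $\lambda=\log(1/\varepsilon)$ and apply Jensen's inequality. ∎

### Entropy

Put
$$S(\rho)=\int_{\mathbb X}(\rho\log\rho-\rho),\qquad \widetilde H_t=\iint\widetilde F_t\log\widetilde F_t\,d\Lambda\,d\Lambda_t',$$
$$s=\nabla\log F_t,\qquad I_t=\mathbb E|s|^2=4\int|\nabla\sqrt{F_t}|^2d\Lambda .$$
When $\nu_n=0$, terms carrying a factor $\nu_n$ are omitted. For $\phi\in-|x|+C_c(\mathbb X)$ and $\psi\in-|x|+C_c(Q_T)$, define
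$$Y_{\phi,\psi}=\langle\mu_n(t),\phi\rangle-\int_{\mathbb X}e^\phi+\int_{Q_t}\psi\,dR_n-2\int_{Q_t}e^\psi .$$

**Lemma 5.** *The following hold uniformly in $\eta$.*

(a) $\widetilde H_t+\int_0^t(\nu_nI+\mathbb EA_=)\le nS(\rho^0)+O(\log n)$.

(b) *For any $L$ pairs $(\phi,\psi)$, we have $\mathbb E\max Y_{\phi,\psi}\le(\widetilde H_t+\log L)/n$. Moreover,*
$$\nu_n\int_0^TI\le Cn.\tag{2.8}$$

(c) *Let $\Psi(Z,y)\ge-|y|^2$ be symmetric in $Z$, and let $Z_{t_l}$ be the configuration just after the $l$-th removal. Then*
$$\mathbb E\sum_l\Psi(Z_{t_l},y_l)\le Cn+2n\int_0^T\mathbb E\int e^{\Psi(Z_t,y)}dy\,dt .$$

*Proof.* The coefficients of (2.4) are smooth and bounded, and all densities have Gaussian bounds. The computations below are justified by using $\log(f+\varepsilon)$ and letting $\varepsilon\downarrow0$.

(a) Along (2.4),
$$\frac d{dt}\int f\log f=-\nu_n\int\frac{|\nabla f|^2}f-\int A_=f-\int A_{\ne}f\log f .$$
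By (2.5), the last integral is exactly the entropy of the functions $\Gamma_{y,y'}f$, which start the evolution with one more recorded removal. These terms cancel when we sum over the number of removals. Hence
$$\widetilde H_t+\int_0^t\Big(\nu_n\iint\frac{|\nabla_X\widetilde F|^2}{\widetilde F}+\mathbb EA_=\Big)=\int F_0\log F_0\,d\Lambda .$$
By Cauchy–Schwarz, the double integral is at least $I$. Stirling's formula evaluates the right side.

(b) Summing the exponential series gives $\iint e^{nY_{\phi,\psi}}d\Lambda\,d\Lambda_t'\le1$. Apply the inequality $\mathbb E\Phi\le\widetilde H_t+\log\iint e^\Phi$ to $\Phi=n\max Y_{\phi,\psi}$. Together with (2.3), this gives $\widetilde H_T\ge-Cn$. Now (a) gives (2.8).

(c) The density $F$ solves (2.4) with the additional source $2n\iint\chi_\eta(y-y')F'\,dy\,dy'$, where $F'=\Gamma_{y,y'}F$. By (2.2) and (2.5),
$$\frac d{dt}\int F\log F\le2n\iint\chi_\eta(y-y')\int F'\Big(1+\log\frac F{F'}\Big)d\Lambda\,dy\,dy' .$$
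Use $F'(1+\log(F/F'))\le Fe^\Psi-F'\Psi$ and integrate in time. Finally, $\int F_T\log F_T\ge-Cn$ as in (b). ∎

### Removing the regularisation

**Proposition 6.** *Fix $n$ and $\nu_n\ge0$. Almost surely (1.1) is globally defined, and its collisions occur at distinct times, each between two particles of opposite sign. Use the same initial data and Brownian motions for the soft system. As $\eta\to0$, its trajectories and removal times converge in probability to those of (1.1), locally in time.*

*Proof.* In this proof constants may depend on $n$ and $\nu_n$, but not on $\eta$. Fix a smooth $\zeta$ with $1_{B_1}\le\zeta\le1_{B_2}$, and let $r<1$.

*Step 1: two close pairs are unlikely.* Let $\Phi=\sum\zeta(x_{ij}/r)\zeta(x_{kl}/r)$, summed over two distinct pairs, which may share a particle. Removals decrease $\Phi$. On its support,
$$|\nu_n\Delta\Phi+v\cdot\nabla\Phi|\le C\Big(r^{-2}+r^{-1}\sum_{i\ne j}r_{ij}^{-1}\Big).$$
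By (2.6), the left side has expectation at most $Cr^2$. By Itô's formula, the probability that the soft system has two pairs simultaneously within distance $r$ before time $T$ is at most $Cr^2$.

*Step 2: an isolated pair.* Stop each system when it first has two such pairs. Before then, while $y=x_{ij}$ satisfies $|y|\le r$,
$$dy=\big(\tfrac2nb_ib_jK_\eta(y)+\beta_t\big)dt+2\sqrt{\nu_n}\,dB,\qquad|\beta_t|\le C/r .$$
The midpoint of the pair and all other particles have drift at most $C/r$. This also applies to (1.1), with $\eta=0$.

For equal signs and $\eta=0$, the function $\zeta(2y/r)\log(1/|y|)$ has drift bounded above, because $-c|y|^{-2}+C_r|y|^{-1}$ is bounded above. So such a pair does not approach distance zero in finite time.

For opposite signs, fix $0<\lambda\le1$ with $2n\nu_n\lambda\le1$. Let $h=e^{-\lambda g_\eta(y)}$ while the pair survives, and $h=0$ afterwards. The drift of $h$, including removal, is
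$$h\Big[\big(2\nu_n\lambda-\tfrac2n\big)\big(\chi_\eta+\lambda|K_\eta|^2\big)+\lambda\beta_t\cdot K_\eta\Big].$$
With $p=\lambda/2\pi$, we have $h\asymp(|y|+\eta)^p$ and $\chi_\eta+|K_\eta|^2\asymp(|y|+\eta)^{-2}$. So the drift is at most $-1$ when $|y|+\eta$ is small, depending on $r$.

Start at a stopping time with $|y|+\eta\le3\varepsilon$. Run until removal, until $|y|=\sqrt\varepsilon$, or until the system is stopped. By optional stopping, the mean duration is $O(\varepsilon^p)$, and the second outcome has probability $O(\varepsilon^{p/2})$. For $\eta=0$, convergence of the nonnegative supermartingale $h$ shows that $\liminf|y|=0$ implies $y\to0$.

*Step 3: induction over collisions.* Suppose the assertions hold through the $k$-th collision, with the survivors at distinct positions. Let $\tau_\varepsilon$ be the first later time at which two particles of (1.1) are within distance $\varepsilon$. The two systems obey the same equations while all distances exceed $\eta$. So Gronwall's lemma extends the convergence up to $\tau_\varepsilon\wedge T$.

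Consequently Step 1 also holds for (1.1), up to $\lim_{\varepsilon\to0}\tau_\varepsilon\wedge T$. Apply Step 2 to both systems from time $\tau_\varepsilon$. Let $\eta\to0$, then $\varepsilon\to0$, then $r\to0$. With probability tending to one, if $\tau_\varepsilon\le T$ then both systems remove the same opposite pair, after a time and with displacements that tend to zero. The other particles stay apart. This proves the assertions through collision $k+1$, and there are at most $n/2$ collisions. ∎

By Proposition 6 we can choose $\eta_n\le e^{-n^2}$ with the following property. With probability at least $1-1/n$, the measures $\mu_n(t)$, $t\le T$, and $R_n$ of the two systems are within bounded-Lipschitz distance $C/n$. **From now on we work with this soft system**, and $n$ is large.

## 3. Compactness: proof of Theorem 2

The energy released in a collision is infinite. Because the potential is logarithmic, it becomes bounded after a cutoff at an exponentially small distance. Lemma 4 controls what happens below that distance.

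Let $\sigma=e^{-C_1n}$ with $C_1$ a large constant. Put
$$\mathcal E=\frac1n\sum_{i<j}b_ib_jg_\sigma(x_{ij}),\qquad u=-\nabla\mathcal E .$$

**Lemma 7.** *We have $\int_0^T\mathbb E|u|^2\le Cn$ and $\int_0^T\mathbb E\sum_i|v_i-u_i|\to0$.*

*Proof.* We have $|K_\eta-K_\sigma|\le|K|1_{B_\sigma}$. So (2.6) bounds the second quantity by $e^{Cn}\sigma$, which tends to zero if $C_1$ is large. Next,
$$u\cdot(v-u)=\frac1n\sum_{i<j}b_ib_j(K_\eta-K_\sigma)(x_{ij})\cdot(u_i-u_j).$$
The mutual force $\frac2nb_ib_jK_\sigma(x_{ij})$ in $u_i-u_j$ contributes nonnegatively, by (2.1). The rest is bounded by the sum of $1_{\{r_{ij}<\sigma\}}/(r_{ij}r_{il})$ over distinct $i,j,l$, whose expectation is again at most $e^{Cn}\sigma$.

Each removal increases $\mathcal E$ by at most $g_\sigma(0)/n+C\eta/\sigma\le C$, and $\mathbb E\mathcal E(0)\le Cn$. To bound $\mathcal E$ below, note that $g_\sigma$ is positive semidefinite on compactly supported signed measures of zero mass. Apply this to $\kappa_n-\kappa_n(\mathbb R^2)\varphi$ to get
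$$\mathcal E\ge-\tfrac12g_\sigma(0)-Cn\big(1+\langle\mu_n,|x|^2\rangle\big).$$
Thus $\mathbb E\mathcal E(T)\ge-Cn$. Itô's formula and integration by parts now give
$$\int_0^T\mathbb E|u|^2\le Cn+\nu_n\int_0^T\mathbb E[u\cdot s].$$
Conclude by Young's inequality and (2.8). ∎

**Tightness.** For $\phi\in C_c^\infty(\mathbb R^2)$, Itô's formula and Lemma 7 give
$$\langle\mu_n^\pm(t)-\mu_n^\pm(0),\phi\rangle=\int_0^t\Big(\frac1n\sum_{b_i=\pm1}u_i\cdot\nabla\phi(x_i)+\nu_n\langle\mu_n^\pm,\Delta\phi\rangle\Big)-\int_{Q_t}\phi\,dR_n+e_n(t),\tag{3.1}$$
where $\mathbb E\sup_t|e_n(t)|\to0$. By (2.6),
$$\mathbb E\exp\big(\lambda nR_n([t,t+h]\times\mathbb R^2)\big)\le\exp(Cn+Cnhe^\lambda).$$
Take $\lambda=\log(1/h)$ and cover $[0,T]$ by intervals of length $h$. This gives
$$\limsup_n\mathbb E\sup_tR_n([t,t+h]\times\mathbb R^2)\le C/\log(1/h).$$
With Lemma 7, it follows that (3.1) is asymptotically equicontinuous in probability. Estimate (2.3) gives compact containment. Hence $(\mu_n,R_n)$ is tight. Every limit point $(\rho,R)$ has $\rho$ continuous, $\rho(0)=\rho^0$ and finite second moments, and $R$ has no atoms in time. Fix a convergent subsequence.

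**Absolute continuity.** Put $J_t(R)=\int_{Q_t}(R\log(R/2)-R)$. Set $S$ and $J_t$ equal to $+\infty$ on measures without a density. By convex duality, $S(\rho(t))+J_t(R)$ is the supremum of countably many of the functionals $Y_{\phi,\psi}$. Pass to the limit in Lemma 5(b), using (2.3), and let $L\to\infty$:
$$\mathbb E\big[S(\rho(t))+J_t(R)\big]\le\liminf_n\widetilde H_t/n\le S(\rho^0).\tag{3.2}$$
The moment bounds control the negative parts. Thus, almost surely, $\rho_\pm$, $R$ and $R\log R$ belong to $L^1(Q_T)$.

**The nonlinear term.** Write $[p]_L=p/\max(1,|p|/L)$ for $p\in\mathbb R^2$. By Lemma 7, replacing $u_i$ by $[u_i]_L$ in (3.1) makes an error of mean at most $C_\phi/L$. Moreover,
$$|u_i-b_i(K_\varepsilon*\kappa_n)(x_i)|\le\sum_{j\ne i}k(x_{ij}),\qquad k=\frac{1_{B_\varepsilon}}{2\pi n|x|},\quad n\|k\|_{L^1}=\varepsilon .$$
By (2.7), replacing $[u_i]_L$ by $b_i[K_\varepsilon*\kappa_n]_L(x_i)$ makes an error of mean at most $C_{\phi,L}/\log(1/\varepsilon)$. The resulting expression is a bounded, weakly continuous function of $\mu_n$.

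Let $n\to\infty$ and then $\varepsilon\to0$. Since $K_\varepsilon*\kappa\to E$ almost everywhere and $\rho$ has a density, the flux becomes $\pm\rho_\pm[E]_L$. The same argument applied to $|[u_i]_L|^2$ gives $\mathbb E\iint|[E]_L|^2\rho_\pm\le C$, uniformly in $L$. We may therefore let $L\to\infty$ and obtain (1.3). With Proposition 6, this proves Theorem 2. ∎

## 4. The entropy cost of repulsion

Let $\mathcal I(\rho)=\int_{\mathbb X}|\nabla\rho|^2/\rho$, with $\nu\mathcal I=0$ if $\nu=0$. The following is the main estimate.

**Proposition 8.** *If $n\nu_n/(\log n)^2\to\infty$, then along the chosen subsequence*
$$\liminf_n\frac1n\int_0^T(\nu_nI+\mathbb EA_=)\ \ge\ \mathbb E\int_0^T\Big(\nu\mathcal I(\rho)+\int(\rho_+^2+\rho_-^2)\Big).$$

We will test $s$ against the short-range repulsive force, restricted to pairs with few neighbours. Under the hypothesis, (2.8) gives
$$\int_0^TI\le Cn^2.\tag{4.1}$$

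### The test field

Fix $M\ge1$ and an integer $m\ge2$, and put $\delta=M/\sqrt n$. Constants may now depend on $m$ and $M$. Sums over $ij$ run over unordered pairs of equal sign.

For such a pair, let $c_{ij}$ be its midpoint. Let $d_{ij}$ be the distance from $c_{ij}$ to the $m$-th nearest other particle of the same sign, or $\infty$ if there is none. Ties have measure zero and are ignored. Define
$$\theta_{ij}=1\wedge(d_{ij}/\delta-4)_+,\qquad G=g_\eta-g_\delta,\qquad \bar K=-\nabla G=K_\eta-K_\delta .$$
By (2.1),
$$0\le G(x)\le\tfrac1{2\pi}\log_+(\delta/|x|),\qquad|\bar K|\le|K|1_{B_\delta},\qquad\bar K\cdot K_\eta\ge|\bar K|^2 .\tag{4.2}$$
The function $U=\frac1n\sum_{ij}\theta_{ij}G(x_{ij})$ is nonnegative, bounded and Lipschitz. Its gradient is $z-w$, where
$$w_i=\frac1n\sum_{j\ne i,\ b_j=b_i}\theta_{ij}\bar K(x_{ij}),\qquad z=\frac1n\sum_{ij}G(x_{ij})\nabla\theta_{ij}.$$
The cutoff $\theta_{ij}$ depends on $x_i$ and $x_j$ only through their midpoint. Its derivatives therefore cancel in $\operatorname{div}w$, and
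$$\mathbb E[w\cdot s]=-\mathbb E\operatorname{div}w=\frac2n\mathbb E\sum_{ij}\theta_{ij}(\chi_\delta-\chi_\eta)(x_{ij}).\tag{4.3}$$

Call an equal-sign pair *sparse* if $r_{ij}<2\delta$ and $d_{ij}\ge3\delta$. Let $\mathcal P$ be the set of sparse pairs. The definition and the triangle inequality give three facts.

- **(P1)** Every disc of radius $\delta$ contains at most $C$ midpoints of sparse pairs.
- **(P2)** A sparse pair remains sparse when another particle is deleted.
- **(P3)** A pair with $r_{ij}<\delta$ and $\theta_{ij}>0$ is sparse. If $ij$ and $il$ are two such pairs, then $jl$ is sparse.

By (P1), each particle belongs to at most $C$ sparse pairs. Summing over dyadic annuli around each $x_l$ also gives
$$\sum_l\sum_{ij\in\mathcal P}(\delta+|x_l-c_{ij}|)^{-2}\le Cn\delta^{-2}\log n\le Cn^2\log n.\tag{4.4}$$

### Singular sums

We use the following consequence of the Sobolev embedding:
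$$\int_{B_r}(r/|x|)^{3/2}f^2\le C\int_{B_r}(f^2+r^2|\nabla f|^2).\tag{4.5}$$
We also need a three-particle Hardy inequality. The factor $1/n$ in it will allow us to sum over all choices of the third particle.

**Lemma 9.** *For $f\in H^1(B_{10}\times B_2)$ and $n\ge2$,*
$$\iint\frac{f(x,y)^2}{|x-y/2|\,|x+y/2|}\le C(\log n)^2\iint\Big(f^2+|\nabla_xf|^2+\frac1n|\nabla_yf|^2\Big).$$

*Proof.* Call the last integral $D$. Apply Hardy's inequality in $\mathbb R^4$, with a cutoff to the unit ball, in the variables $(x,\sqrt n\,y)$. It gives
$$\iint\frac{f^2}{|x|^2+n|y|^2}\le CD.\tag{4.6}$$
Fix $y$. Let $V(x)=|x-y/2|^{-1}|x+y/2|^{-1}$ and $r=\min(10,\sqrt n|y|)$. On $B_{10}\setminus B_r$ we have $V\le8/(|x|^2+n|y|^2)$, so (4.6) controls that region.

For $p\ge3$ with conjugate exponent $p'$, direct integration gives $\|V\|_{L^{p'}(\mathbb R^2)}\le Cp|y|^{-2/p}$. The planar Sobolev inequality $\|f\|_{L^{2p}(B_1)}\le C\sqrt p\,\|f\|_{H^1(B_1)}$, scaling and Hölder's inequality then give
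$$\int_{B_r}Vf^2\,dx\le Cp^2(r/|y|)^{2/p}\int_{B_r}\big(|\nabla_xf|^2+r^{-2}f^2\big)dx .$$
Take $p=3+\log n$, so that $(r/|y|)^{2/p}\le e$. On $B_r$ we have $r^{-2}\le1+2/(|x|^2+n|y|^2)$. Integrate in $y$ and use (4.6) again. ∎

**Lemma 10.** *Put $\mathcal T=\sum_{ij\in\mathcal P}\sum_{l\ne i,j}(r_{il}r_{jl})^{-1}$, where $l$ has either sign. Then:*

(a) $\int_0^T\mathbb E\sum_{ij\in\mathcal P}\delta/r_{ij}\le Cn$ *and* $\int_0^T\mathbb E|z|^2\le C$.

(b) $\int_0^T\mathbb E\mathcal T\le Cn^2(\log n)^2$.

(c) $\int_0^T\mathbb E|z\cdot v|\le C(\log n)^2$.

*Proof.* (a) Fix $c_{ij}$ and all other particles, which fixes $d_{ij}$. Apply (4.5) to $\sqrt{F_t}$ in the variable $x_{ij}\in B_{2\delta}$. Summing over pairs gives
$$\mathbb E\sum_{\mathcal P}\delta/r_{ij}\le C\,\mathbb E\sum_{\mathcal P}\big(1+\delta^2|s_i|^2+\delta^2|s_j|^2\big)\le C(n+I/n).$$
Now use (4.1).

The gradient $\nabla\theta_{ij}$ has size at most $C/\delta$. It involves only $i$, $j$ and the $m$-th neighbour, all within $5\delta$ of $c_{ij}$. By (P1) and (4.2),
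$$|z|^2\le C(n\delta)^{-2}\sum_{\mathcal P}G(x_{ij})^2\le\frac Cn\sum_{\mathcal P}\delta/r_{ij}.$$

(b) Terms with $|x_l-c_{ij}|\ge10\delta$ are covered by (4.4). For the others, (P2) lets us replace the condition $d_{ij}\ge3\delta$ by the same condition in the configuration with $l$ deleted. At fixed $c_{ij}$, that condition depends on neither $x_l$ nor $x_{ij}$.

Apply Lemma 9 to $\sqrt{F_t}$, with $x=(x_l-c_{ij})/\delta$ and $y=x_{ij}/\delta$. These terms then have total expectation at most
$$C(\log n)^2\,\mathbb E\sum_l\sum_{ij\in\mathcal P(Z\setminus l)}1_{\{|x_l-c_{ij}|<10\delta\}}\Big(\delta^{-2}+|s_l|^2+\frac{|s_i|^2+|s_j|^2}n\Big).$$
By (P1), the inner sum has at most $C$ terms. The whole expression is therefore at most $C(\log n)^2(n^2+I)$. Use (4.1).

(c) Consider a pair contributing to $z$, and let $k$ be its $m$-th neighbour. Then $r_{ij}<\delta$, $4\delta\le|x_k-c_{ij}|\le5\delta$, and
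$$|v\cdot\nabla\theta_{ij}|\le\delta^{-1}\big|v_k-\tfrac12(v_i+v_j)\big|.$$
The three particles have the same sign, and the force between $i$ and $j$ cancels. Using (2.1) for particles farther than $10\delta$ from $c_{ij}$, we obtain
$$n|v\cdot\nabla\theta_{ij}|\le C\sum_l(\delta+|x_l-c_{ij}|)^{-2}+C\sum_{k'\in\{i,j,k\}}\ \sum_{l\notin\{i,j,k\}}\frac{1_{\{r_{k'l}<15\delta\}}}{\delta\,r_{k'l}}.\tag{4.7}$$
Sum over the contributing pairs. The first term is controlled by (4.4).

For the second, call a particle *marked* if it lies within $5\delta$ of the midpoint of a sparse pair, and is either a member of that pair or one of its $m$ nearest neighbours of the same sign. By (P1), each disc of radius $\delta$ contains at most $C$ marked particles. In (4.7), the particle $k'$ is still marked after $l$ is deleted, and each $k'$ arises from at most $C$ pairs.

Fix all particles except $l$. Apply (4.5) in $x_l$ on the discs of radius $15\delta$ about the marked particles of $Z\setminus l$. These discs have bounded overlap. So the second term has total expectation at most $C(n\delta^{-2}+I)$.

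If $r_{ij}\ge n^{-20}$, then $G(x_{ij})\le C\log n$. Such pairs thus contribute at most $C(\log n)^2(1+I/n^2)$ to $\mathbb E|z\cdot v|$.

For the remaining pairs, use $G(x_{ij})\le Cn^{-5}r_{ij}^{-1/2}$ and $|v\cdot\nabla\theta_{ij}|\le C(n\delta)^{-1}\sum_{k\ne l}r_{kl}^{-1}$. By Young's inequality and (4.5), their contribution is at most
$$Cn^{-4}\,\mathbb E\sum_{k\ne l}r_{kl}^{-3/2}\le Cn^{-4}(n^2+nI).$$
Conclude by (4.1). ∎

### The balance between repulsion and noise

**Lemma 11.** $\displaystyle\frac1{\nu_n}\int_0^T\mathbb E|w|^2\le\int_0^T\mathbb E[w\cdot s]+o(n)$.

*Proof.* Put $D=\frac2{n^2}\sum_{ij}\theta_{ij}|\bar K(x_{ij})|^2$. Expanding the square and using (P3) gives $|w|^2\le D+C\mathcal T/n^2$.

Next, $w\cdot v=\frac1n\sum_{ij}\theta_{ij}\bar K(x_{ij})\cdot(v_i-v_j)$, where
$$v_i-v_j=\frac2nK_\eta(x_{ij})+\frac{b_i}n\sum_{l\ne i,j}b_l\big(K_\eta(x_{il})-K_\eta(x_{jl})\big).$$
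By (2.1) and (4.2), $w\cdot v\ge D-C\mathcal T/n^2$. Hence
$$|w|^2\le w\cdot v+C\mathcal T/n^2.\tag{4.8}$$

Test the equation for $F$ with $U$, and let $j_l$ be the jump of $U$ at the $l$-th removal. This gives
$$\int_0^T\mathbb E[w\cdot(v-\nu_ns)]=\int_0^T\mathbb E[z\cdot(v-\nu_ns)]+\mathbb EU(Z_0)-\mathbb EU(Z_T)+\mathbb E\sum_lj_l .\tag{4.9}$$
Here $U\ge0$ and $\mathbb EU(Z_0)\le Cn\|G\|_{L^1}\le C$.

A removal at $y$ deletes nonnegative terms of $U$. It changes a surviving cutoff $\theta_{ij}$ only if $|c_{ij}-y|<6\delta$. Define
$$\Psi(Z,y)=\log\Big(e^{-|y|^2}+\sum_{ij\in\mathcal P(Z)}\frac\delta{r_{ij}}1_{\{|c_{ij}-y|<6\delta\}}\Big).$$
By (P1) and (4.2), $nj_l\le C\big(\Psi(Z_{t_l},y_l)+|y_l|^2\big)$. By Lemma 10(a), $\int_0^T\mathbb E\int e^\Psi dy\le C$. So Lemma 5(c) and (2.3) give $\mathbb E\sum_lj_l\le C$.

Finally, $\nu_n\int_0^T\mathbb E|z||s|\le C\sqrt{n\nu_n}$ by Lemma 10(a) and (2.8). Combining these bounds with (4.8), (4.9) and Lemma 10 gives
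$$\int_0^T\mathbb E|w|^2\le\nu_n\int_0^T\mathbb E[w\cdot s]+C(\log n)^2+C\sqrt{n\nu_n}.$$
The last two terms are $o(n\nu_n)$. ∎

### Proof of Proposition 8

Fix finitely many fields $\xi^k\in C_c^\infty(\mathbb X;\mathbb R^2)$, and put $\mathcal I_k(\mu)=\langle\mu,-2\operatorname{div}\xi^k-|\xi^k|^2\rangle$. The functional $\mathcal I$ is the supremum of countably many such expressions.

Let $\alpha_k$ be probability weights proportional to $\exp(\sqrt n\,\mathcal I_k(\mu_n))$, and set $\Xi_i=\sum_k\alpha_k\xi^k(x_i,b_i)$. Then $|\nabla_i\alpha_k|\le C/\sqrt n$ and $\sum_k\alpha_k\mathcal I_k\ge\max_k\mathcal I_k-C/\sqrt n$. Integration by parts and convexity give
$$\mathbb E\big[2s\cdot\Xi-|\Xi|^2\big]\ge n\,\mathbb E\max_k\mathcal I_k(\mu_n)-C\sqrt n .$$
For equal signs, $|\Xi_i-\Xi_j|\le Cr_{ij}$. Hence $|\Xi\cdot w|\le C|\mathcal P|/n\le C$.

Expand $\nu_n\mathbb E|s-\Xi-w/\nu_n|^2\ge0$, and use Lemma 11, (4.3) and $\theta_{ij}\le1$:
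$$\frac1n\int_0^T(\nu_nI+\mathbb EA_=)\ge\int_0^T\mathbb E\Big[\nu_n\max_k\mathcal I_k(\mu_n)+\frac2{n^2}\sum_{ij}\theta_{ij}\chi_\delta(x_{ij})\Big]-o(1).\tag{4.10}$$

Let $\mu_n'$ be the part of $\mu_n$ carried by particles with fewer than $m$ others within distance $6\delta$. Apply (2.7) with $k=m^{-1}1_{B_{6\delta}}$. It shows that, for fixed $M$, the expected mass of $\mu_n-\mu_n'$ tends to zero as $m\to\infty$, uniformly in $n$ and $t$.

Two equal-sign particles of $\mu_n'$ within distance $\delta$ have $\theta_{ij}=1$. Since $\chi_\delta=\varphi_\delta*\varphi_\delta$, for any finitely many $f_k\in C_c(\mathbb X)$ we get
$$\frac2{n^2}\sum_{ij}\theta_{ij}\chi_\delta(x_{ij})+\frac{\chi(0)}{M^2}\ \ge\ \|\varphi_\delta*\mu_n'\|_{L^2(\mathbb X)}^2\ \ge\ \max_k\big(2\langle\mu_n',\varphi_\delta*f_k\rangle-\|f_k\|_{L^2}^2\big).$$
Insert this in (4.10). Let $n\to\infty$, then $m\to\infty$, then $M\to\infty$. Finally, let $\xi^k$ and $f_k$ exhaust countable dense families containing zero, and use monotone convergence. ∎

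## 5. Identification of the limit

**Lemma 12.** *Let $(\rho,R)$ solve (1.3), with $\rho_\pm\in L^2(Q_T)$ and $\rho(T)$ of finite second moment. Then $\rho_\pm\le\|\rho^0\|_\infty$ and*
$$S(\rho(T))+\nu\int_0^T\mathcal I(\rho)+\iint\kappa^2\ \ge\ S(\rho^0)-\iint R\log(\rho_+\rho_-).\tag{5.1}$$

*Proof.* We have $\nabla E\in L^2(Q_T)$ and $\operatorname{div}E=\kappa$. Write $f^h=f*\varphi_h$. The DiPerna–Lions commutator lemma [3] states that
$$\operatorname{div}(f^hE)-\operatorname{div}(fE)^h\to0\quad\text{in }L^1(Q_T)\qquad\text{if } f,\nabla E\in L^2(Q_T).$$
Let $\beta$ be convex and $C^2$, with $\beta(0)=0$ and $\beta',\beta''$ bounded. The function $\Pi(r)=r\beta'(r)-\beta(r)$ is nondecreasing on $[0,\infty)$. Mollifying (1.3) gives, as $h\to0$,
$$\int\beta(\rho_\pm^h(t))-\int\beta(\rho_\pm^h(0))=\int_{Q_t}\Big(\mp\Pi(\rho_\pm^h)\kappa-\nu\beta''(\rho_\pm^h)|\nabla\rho_\pm^h|^2-\beta'(\rho_\pm^h)R^h\Big)+o(1).$$
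Add the two signs. The first terms on the right converge to
$$-\int_{Q_t}(\Pi(\rho_+)-\Pi(\rho_-))(\rho_+-\rho_-)\le0.$$
Choosing $\beta$ nondecreasing and vanishing exactly on $[0,\|\rho^0\|_\infty]$ proves the upper bound.

Since $\rho$ is bounded, we may now take $\beta'(r)=\log(r+\varepsilon)$. Then $\Pi(r)=r-\varepsilon\log(1+r/\varepsilon)$. By convexity of $\mathcal I$,
$$\sum_\pm\int\beta''(\rho_\pm^h)|\nabla\rho_\pm^h|^2\le\mathcal I(\rho^h)\le\mathcal I(\rho).$$
Let $h\to0$ and then $\varepsilon\downarrow0$. Monotone and dominated convergence give (5.1). ∎

### Proof of Theorem 1

Lemma 5(a), (3.2) and Proposition 8 give
$$\mathbb E\Big[S(\rho(T))+\iint\Big(R\log\frac R2-R\Big)+\nu\int_0^T\mathcal I(\rho)+\iint(\rho_+^2+\rho_-^2)\Big]\le S(\rho^0).$$
Every term is therefore almost surely finite, and Lemma 12 applies. Insert (5.1) and use $\rho_+^2+\rho_-^2-\kappa^2=2\rho_+\rho_-$:
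$$\mathbb E\iint\Big(R\log\frac R{2\rho_+\rho_-}-R+2\rho_+\rho_-\Big)\le0 .$$
The integrand is nonnegative and vanishes only where $R=2\rho_+\rho_-$. This proves (1.4).

It remains to prove uniqueness of bounded solutions. Convergence then follows, because the only limit point is deterministic and continuous in time.

*Case $\nu>0$.* Let $\|\cdot\|$ be the norm of $L^1\cap L^\infty$, so that $\|K*f\|_\infty\le C\|f\|$. For two bounded solutions, Duhamel's formula gives
$$\|\rho(t)-\tilde\rho(t)\|\le C\int_0^t\big(1+(\nu(t-t'))^{-1/2}\big)\|\rho(t')-\tilde\rho(t')\|\,dt' .$$
Hence they agree.

*Case $\nu=0$ and $\rho^0$ Lipschitz.* For a bounded solution, $E$ is bounded and log-Lipschitz, and has bounded divergence. The flows $X_\pm$ of $\pm E$ satisfy
$$|X_\pm(t';t,x)-X_\pm(t';t,y)|\le C|x-y|^{e^{-c(t-t')}}\qquad(t'\le t,\ |x-y|\le1).$$
The equation reads $(\partial_t\pm E\cdot\nabla)\rho_\pm=-(\rho_++\rho_-)\rho_\pm$. Uniqueness for linear transport equations [3] gives
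$$\rho_\pm(t,x)=\rho_\pm^0(X_\pm(0;t,x))\exp\Big(-\int_0^t(\rho_++\rho_-)(t',X_\pm(t';t,x))\,dt'\Big).$$
Keep the flows fixed and iterate this formula, starting from zero. The nonnegative iterates converge to $\rho$ in $L^\infty$. Their Hölder norms $N_k(t)$ of exponent $e^{-ct}$ satisfy $N_{k+1}(t)\le C+C\int_0^tN_k$, so they are uniformly bounded.

Thus $\rho$ is Hölder continuous in space and compactly supported, and $E$ is Lipschitz by Schauder's estimate. Repeating the argument with exponent one shows that $\rho$ is Lipschitz in space. For two solutions we now have
$$|(\partial_t\pm E\cdot\nabla)(\rho_\pm-\tilde\rho_\pm)|\le|E-\tilde E||\nabla\tilde\rho_\pm|+C\|\rho-\tilde\rho\|_\infty\le C'\|\rho-\tilde\rho\|_\infty .$$
Gronwall's lemma finishes the proof. ∎

### Proof of Corollary 3

Put $\omega=\rho_++\rho_--|\kappa|\ge0$. Comparing (1.2) with (1.3) gives $\operatorname{div}(\omega E)=0$ for almost every $t$.

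The potential $g*\kappa$ is $C^1$ with bounded gradient $-E$, and $\omega\in L^1$. Test with this potential times a cutoff to a large disc, and let the radius tend to infinity. We get $\int\omega|E|^2=0$. Hence $\omega=0$, so $\rho_\pm=\kappa_\pm$ are bounded and $\rho_+\rho_-=0$.

If $\nu>0$, Theorem 1 gives $R=0$. If $\nu=0$, the left side of (5.1) is finite, which again forces $R=0$. By (1.3), the total mass is then constant. ∎
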